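# The Moore–Witten formula for 4-manifolds with $b_+=1$, and Witten's formula for families

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a closed, oriented, simply connected smooth 4-manifold. When $b_+(X)=1$, both its Donaldson invariants and its Seiberg–Witten invariants depend on a chamber. Göttsche [G] expressed the jumps of the Donaldson invariants by modular forms, assuming the conjecture of Kotschick and Morgan [K-M] that these jumps are homotopy invariants. The jumps say nothing about the smooth structure. The invariants themselves are the subject of the following prediction.

**Conjecture 1.1** [M-W]. *If $b_+(X)=1$, the Donaldson invariants of $X$ are the sum of the $u$-plane integral, which depends only on the intersection form and the period point, and an explicit linear combination of the Seiberg–Witten invariants of all dimensions.*

For $\mathbb P^2$ and $\mathbb P^1\times\mathbb P^1$, where the second term is absent, this was verified in [M-O], [G-M-O], [Ma]. Göttsche and Zagier [G-Z] summed the wall-crossing terms between boundary points of the positive cone and obtained expressions in basic classes. For projective surfaces, the wall-crossing formula and, when $p_g>0$, Witten's formula [Wi] were proved algebraically in [Mo], [G-N-Y1], [G-N-Y2].

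For general $X$, Pidstrigach–Tyurin [P-T] and Okonek–Teleman [O-T] proposed to use the moduli space of $SO(3)$ monopoles as a cobordism. Feehan and Leness [F-L2] derived from it a formula with undetermined coefficients, assuming a hypothesis on gluing maps near bubbling solutions. Under this hypothesis they proved Witten's formula for manifolds of simple type with $b_+>1$ [F-L3]. A gluing approach to the Kotschick–Morgan conjecture is given in [C].

In this paper we prove conjecture 1.1 for all $X$, in the explicit form of theorem 3.2. The method also applies to the parametrized invariants of diffeomorphisms and bundles, introduced by Ruberman [R1], [R2], [R3] and developed in [Kn], [B-K], [A-R]. Theorem 3.3 shows that for bundles over spheres the parametrized Seiberg–Witten invariants determine the parametrized Donaldson invariants, and that in the case of simple type they are related by Witten's formula. We assume neither the Kotschick–Morgan conjecture nor the gluing hypothesis. Göttsche's formula and Witten's formula for simply connected manifolds follow as special cases.

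The idea is to compute the contribution of a Seiberg–Witten stratum to the cobordism without describing its neighbourhood. We first show that this contribution is the Seiberg–Witten invariant times a diffeomorphism invariant $C$. Then we show that $C$ can be recovered from the corresponding invariants of $X\#\overline{\mathbb P}{}^2$, and also from those of $X\#(S^2\times S^2)$. By Wall's theorems, $C$ is therefore a homotopy invariant. The connected sum relations become differential equations for a generating function, which we solve by Jacobi theta functions. The only gluing needed is along a single neck $S^3\times[-T,T]$, for solutions without bubbles.

Several ideas are borrowed. Ruberman [R1] recovered the invariants of one summand by crossing a wall in the other. The passage from blowup relations to differential equations, and their normalization on ruled surfaces, are Göttsche's, and our lemma 4.11 is modelled on Zagier's lemma in [G]. Feehan and Leness fixed coefficients by means of known examples. Our last step follows [G-N-Y2], where a residue is moved to the monopole point and the superconformal point is shown not to contribute.

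## 2. Background material

**Notation 2.1.** We identify $H_2(X,\mathbb Z)$ with $H^2(X,\mathbb Z)$ and write the intersection form as a product. The signature is $\sigma$, the class of a point is $x$, and $K$ always denotes a characteristic class. For a power series in $h\in H_2(X)$, the part of degree $d$ is written $\{\cdot\}_d$. For $\xi\equiv w \bmod 2$ we put
$$\varepsilon(w,\xi)=(-1)^{(w+\xi)^2/4}.$$

### 2.1. The invariants

We consider a smooth bundle $\mathcal X\to B$ with fibre $X$ and $\dim B=k$. For $k=0$ the base is a point. For $k>0$ we take $B=S^k$, and $\mathcal X$ is given by an element of $\pi_{k-1}$ of the group of diffeomorphisms fixing a ball. If $k=1$, this element is required to act trivially on homology. Every class in $H^2(X,\mathbb Z)$ then has a unique extension to $\mathcal X$ that vanishes on the section given by the ball. Put
$$\chi=(b_++1-k)/2.$$
We treat two cases.

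* **Case I:** $k=0$ and $b_+=1$, so that $\chi=1$.
* **Case II:** $\chi$ is an integer $\ge2$, and if $k>0$ the ordinary Seiberg–Witten invariants of $X$ vanish. The last condition is automatic for odd $k$.

The Donaldson invariants $D^w$ are defined by the instanton moduli spaces of a generic family of metrics over $B$, with $\mu=-p_1/4$, as in [Kr-Mr], [R2]. They occur in the degrees
$$\delta=4\kappa-3\chi-k\equiv-w^2-3\chi-k \pmod 4,$$
where $\kappa=c_2-c_1^2/4$ is the charge. For such $\delta$ we write
$$D^w_{\delta,m}=D^w(h^{\delta-2m}x^m)/(\delta-2m)!.$$
We use Donaldson's orientations $o(w)$, for which $o(w')=(-1)^{(w-w')^2/4}o(w)$ [D1].

The Seiberg–Witten moduli space of $K$ over $B$ has dimension $2j(K)$, where
$$j(K)=(K^2-\sigma)/8-\chi.$$
The invariant $SW(K)$ is the integral over it of $U^{j(K)}$, where $U$ is the hyperplane class. In case II the function $SW$ has finite support, and charge conjugation gives $SW(-K)=(-1)^{\chi+k}SW(K)$. We say that $\mathcal X$ has *simple type* if $SW(K)=0$ whenever $j(K)>0$.

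In case I let $\omega$ be the period point, taken in a fixed component of the positive cone. For a perturbing form of class $\Lambda$, the invariant is $SW^+(K)$ or $SW^-(K)$ according to the sign of $(K-\Lambda)\omega$. We have $SW^+(-K)=-SW^-(K)$. We choose signs so that the wall-crossing formula [L-L] reads
$$SW^+(K)-SW^-(K)=1\qquad\text{for } j(K)\ge0 .$$
The overall sign of $D^w$ relative to $SW$ is a convention depending only on $b_+$ and $k$. We fix it in (4.5). In case I this gives the convention of [G].

### 2.2. Blowup formulas

Let $\widehat X=X\#\overline{\mathbb P}{}^2$, with exceptional class $E$. We have ([F-S1], [G], [F-S2])
$$D^w_{\widehat X}(z)=D^w_X(z),\qquad D^{w+E}_{\widehat X}(Ez)=D^w_X(z),\qquad D^{w+E}_{\widehat X}(E^3z)=-D^w_X(xz),\tag{2.1}$$
$$SW_{\widehat X}(K+(2n+1)E)=SW_X(K)\qquad\text{if } j(K)\ge n(n+1)/2.\tag{2.2}$$
In case I the period point of $\widehat X$ is taken close to $\omega$, and (2.2) holds for $SW^\pm$. A family is blown up inside the fixed ball, and the proofs by stretching the neck are unchanged (compare §4.4). As usual, the second formula of (2.1) defines $D^w$ for even $w$.

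### 2.3. Cusps and ruled surfaces

Let $b_+=1$. A *standard cusp* is a primitive class $F$ with $F^2=0$ and $F\omega>0$, such that the lattice $F^\perp/\mathbb ZF$ is diagonal. If $KF=0$, then $K^2\le\sigma$, and so $j(K)<0$. We may therefore define
$$SW_F(K)=SW^{\operatorname{sgn}(KF)}(K),$$
with the value $0$ for $KF=0$. This is an odd function of $K$.

For each $c>0$, only finitely many integral classes $A$ satisfy $A^2\ge-c$, $AF>0$ and $A\omega\le c$. To see this, write $A=aF+bG+A'$, where $F,G$ are isotropic, span a real plane containing $\omega$, and satisfy $FG=1$, and where $A'$ is orthogonal to this plane. Then $b\ge1$, hence $a\ge-c/2$, and the inequalities bound $a$, $b$ and $A'$. Together with the compactness theorem for monopoles, this shows that $SW_F$ has finite support.

**Lemma 2.2** (cf. [Q]). *Let $X_0$ be a Hirzebruch surface blown up in $n\ge0$ points, with fibre class $F$ and Kähler class $\omega_0$. Then $SW_F=0$. If $wF$ is odd and $t>0$ is small, there is no instanton with $c_1=w$ and charge $\le\kappa$ for a Kähler metric in the class $\omega=F+t\omega_0$.*

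*Proof.* If $SW^\mp(K)\neq0$, then $(K_{X_0}\pm K)/2$ is effective, so $\pm KF\ge2$. This proves the first claim.

By the finiteness statement above, for small $t$ there is no $\xi\equiv w$ with $\xi^2\ge-4\kappa$ and $\xi F>0\ge\xi\omega$. An instanton would give a semistable bundle of odd degree on the fibres. The larger summand on the generic fibre saturates to a line subsheaf $L$, and $2c_1(L)-w$ would be such a class $\xi$. ∎

Every pair $(H^2(X,\mathbb Z),F)$ with $F$ a standard cusp is isometric to the pair given by some such $X_0$.

## 3. Main theorems

**Notation 3.1.** Let $\partial=p\,\frac{d}{dp}$ and
$$\eta=p^{1/24}\prod_{n>0}(1-p^n),\qquad \vartheta_2=\sum_{n\in\mathbb Z}p^{(2n+1)^2/8},\qquad \vartheta_4=\sum_{n\in\mathbb Z}(-1)^np^{n^2/2}.$$
For $i=2,4$ and $A\in H^2(X,\mathbb Z)$ put
$$Z_i(A)=\operatorname{Coeff}_{p^0}\left[p^{-A^2/8}\,\frac{\vartheta_i^{\,\delta+\sigma+11}}{\eta^{\,3\delta+9}}\Big(6\,\partial\log\frac{\vartheta_i}{\eta}\Big)^m\Big\{\exp\Big(\frac{Ah}2+h^2\,\partial\log\vartheta_i\Big)\Big\}_{\delta-2m}\right].$$

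**Theorem 3.2.** *Let $X$ be simply connected with $b_+=1$. Let $F$ be a standard cusp, and let $wF$ be odd. Then for every generic metric, with period point $\omega$,*
$$D^w_{\delta,m}=\sum_{\substack{\xi\equiv w\ (2)\\ \xi F>0>\xi\omega}}\varepsilon(w,\xi)\,Z_4(\xi)\;+\;\frac14\sum_K(-1)^{(w^2+wK)/2}\,SW_F(K)\,Z_2(K).\tag{3.1}$$

**Theorem 3.3.** *Let $\mathcal X\to B$ be as in case II.*

1. *$D^w_{\delta,m}$ is a linear combination of the $SW(K)$, with coefficients depending only on the intersection form and on $k,w,\delta,m,K$.*
2. *If $\mathcal X$ has simple type, then*
$$D^w_{\delta,m}=2^{\,2+7\chi+\sigma+k+m}\sum_K(-1)^{(w^2+wK)/2}\,SW(K)\,\big\{e^{h^2/2+Kh}\big\}_{\delta-2m}.\tag{3.2}$$

**Remark 3.4.**

1. Theorem 3.2 gives the Donaldson invariants for every $X$ with $b_+=1$ and every $w$. Indeed, by (2.1) we may pass to $X\#2\overline{\mathbb P}{}^2$ and the class $w+E_1$, which is neither even nor characteristic. If $H,e_1,e_2,\dots$ is a diagonal basis with $H^2=1$ and $H\omega>0$, this class has odd product with one of the standard cusps $H-e_i$.

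2. Up to sign, $Z_4(\xi)$ is the wall-crossing term of [G], written in the variable $p^{1/2}=-q$. So the wall-crossing formula holds unconditionally.

3. By [M-W], the $u$-plane integral vanishes at $F$. It jumps by the terms $Z_4$ at the Donaldson walls, and its other jumps cancel those of the Seiberg–Witten contribution. Moving the period point from $F$ to $\omega$ turns conjecture 1.1 into (3.1), which is the form that we prove.

4. Each of the two sums in (3.1) satisfies the last two formulas of (2.1). This follows by summing over the classes $A-(2n+1)E$, evaluating at $h+tE$, and using
$$\eta^{-3}e^{-t^2\partial\log\vartheta_i}\sum_n(-1)^np^{(2n+1)^2/8}e^{(n+1/2)t}=t-t^3\,\partial\log(\vartheta_i/\eta)+O(t^5).$$
The same holds for the right side of (3.2), because $e^{-t^2/2}\sinh t=t-t^3/3+O(t^5)$.

As an application, the two theories carry the same information when $b_+=1$. Let $D^w_F$ be $D^w$ minus the first sum in (3.1). It is the Donaldson invariant at the cusp $F$.

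**Corollary 3.5.** *$D^w_F$ and $SW_F$ determine each other. Moreover $D^w_F((x^2-4)^nz)=0$ for all $z$ if and only if $SW_F(K)=0$ for all $K$ with $j(K)\ge n$.*

*Proof.* The term $Z_2(K)$ is the coefficient of $p^{j(K)}$ in a power series. Inserting $x$ multiplies this series by
$$6\,\vartheta_2^2\,\eta^{-6}\,\partial\log(\vartheta_2/\eta)=2+64p+\cdots .$$
So $(x^2-4)^n$ kills the terms with $j(K)<n$. Let $J$ be the largest value of $j$ on the support of $SW_F$. Then $D^w_F((x^2-4)^J(1+x/2)e^h)$ is a universal nonzero multiple of
$$e^{h^2/2}\sum_{j(K)=J}(-1)^{(w^2+wK)/2}SW_F(K)e^{Kh}.$$
No degrees are lost here, since this function of $h$ has the parity of $\delta$. It determines the $SW_F(K)$ with $j(K)=J$. We subtract their contribution and continue. ∎

## 4. Proof of the main theorems

In §§4.1–4.3 we define the invariant $C$ and express $D^w$ in terms of $SW$ and $C$. In §4.4 we prove three connected sum relations. In §4.5 we use them to determine $C$ up to one power series $\lambda_\chi$ for each $\chi$. We find $\lambda_1$ in §4.6, and conclude in §4.7 by a residue calculation.

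### 4.1. The perturbed equations

Let $P$ be a manifold of parameters with a smooth map to $B$, and pull $\mathcal X$ back to $P$. On the fibres choose, smoothly in the parameter, a metric, spinor bundles $W^\pm$ with a spin$^c$ connection, and a Hermitian line bundle with connection.

A *configuration* consists of a parameter, a Hermitian bundle $V$ of rank 2 whose determinant is this line bundle, a connection $A$ on $V$ inducing the given connection, and a section $\Phi$ of $W^+\otimes V$. We use $W^{1,r}$ configurations with $r>4$. We divide by the unitary automorphisms of *constant* determinant, so that the usual circle action is included in the gauge group. Put
$$\Lambda=c_1(W^+)+c_1(V),\qquad \kappa=(\Lambda^2-\sigma)/4-1.\tag{4.1}$$
A configuration has *level* $l$ if $V$ has charge $\kappa-l$. The Dirac operator $D_A$ then has complex index $1+l$. The equations are those of [F-L1], with a perturbation $\nu=(\nu_1,\nu_2)$:
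$$(F_A^+)_0-(\Phi\Phi^*)_{00}=\nu_1,\qquad D_A\Phi=\nu_2 .\tag{4.2}$$

A configuration is *abelian* if there is a parallel splitting $V=L_1\oplus L_2$ with $0\ne\Phi\in\Gamma(W^+\otimes L_1)$. Its *class* is $K=c_1(W^+\otimes L_1)$. We always write $\xi=K-\Lambda=c_1(L_1)-c_1(L_2)$, so that the level is $l=\kappa+\xi^2/4$. A configuration with $\Phi\neq0$ that is not abelian has trivial stabilizer, and we call it *free*.

In place of holonomy perturbations we use a class of perturbations that do not see bubbles.

**Definition 4.1.** Let $R=(1+\nabla_A^*\nabla_A)^{-1}$, acting on sections of $V$. A *word* is a finite sum of expressions
$$u=a_nR\,a_{n-1}R\cdots a_1R\,\langle\Phi,\psi\rangle,\qquad n\ge1,$$
where the $a_i$ are smooth functions and $\psi$ is a smooth spinor on the total space of the family.

An *admissible function* is a smooth function of the parameter, of $\int|\Phi|^4$, and of finitely many $L^2$ products of words.

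An *admissible perturbation* is a finite sum of terms $f\cdot(\varpi\otimes(uu'^*)_{\mathfrak{su}(V)},\,0)$ and $f\cdot(0,\,\psi\otimes u)$. Here $u,u'$ are words, $\varpi$ and $\psi$ are smooth sections of $\Lambda^+$ and $W^-$, and $f$ is an admissible function that vanishes when $\int|\Phi|^4$ is large. For transversality we also allow series of such terms. Their coefficients must decrease so fast that the series converges uniformly, and with all derivatives on bounded sets.

**Lemma 4.2.**

1. *A word is a smooth $W^{2,r}$-valued function of the configuration. Over a compact set of parameters, $\|u\|_\infty\le c\|\Phi\|_{L^4}$ with $c$ independent of $V$ and $A$.*
2. *The words are dense in $L^2(V)$ at a free configuration, and in $L^2(L_1)$ at an abelian one. Admissible functions separate the gauge classes of configurations with $\Phi\ne0$, of all levels.*
3. *At a smooth abelian configuration the words have no common zero, and the differentials of admissible functions separate the smooth abelian tangent vectors modulo gauge.*

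*Proof.* (1) The operator $1+\nabla_A^*\nabla_A:W^{2,r}\to L^r$ is invertible and polynomial in $A$. Kato's inequality gives $|Ru|\le(1+\Delta)^{-1}|u|$, and the scalar resolvent maps $L^4$ to $L^\infty$.

(2) Let $J:L^2(V)\to L^2(V')$ be a bounded operator that commutes with functions and intertwines the resolvents. It is a bundle map, and it is of class $W^{2,2}$ because it preserves the domains of the Laplacians. The first order part of the identity $\nabla^*\nabla J=J\nabla^*\nabla$ then shows that $J$ is parallel.

Apply this to the orthogonal projection onto the closure of the words. This closure consists of the $L^2$ sections of a parallel subbundle. The subbundle contains every $\langle\Phi,\psi\rangle$, because $R$ is injective. This proves density. If two configurations have the same parameter and the same products of words, we obtain an isometry $J$ between the two closures. It is parallel and takes $\Phi$ to $\Phi'$, so it yields a gauge equivalence.

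(3) Since $R^2$ maps $L^2$ onto $W^{4,2}\subset C^1$, the words of the form $R^2u$ are dense in $C^1(L_1)$. In particular they have no common zero.

Let $(\dot A,\dot\Phi)$ be killed by all admissible functions. Since $au$ is a word for every function $a$, the pointwise products $u\overline{u'}$ have zero variation. Hence $\dot u=ig\,u$ for a single real function $g$. After a gauge change, all words have zero variation. Differentiating $(1+\nabla^*\nabla)Ru=u$ shows that the variation of $\nabla^*\nabla$ kills a $C^1$-dense set. Thus $\dot A=0$, and then $\dot\Phi=0$. ∎

By (1), admissible perturbations are uniformly bounded and change the linearization by compact operators. An *ideal solution* is a solution of level $l\ge0$ together with $l$ unordered points of the fibre, called bubbles.

**Lemma 4.3.** *Over a compact set of parameters, the ideal solutions form a compact space in the Uhlenbeck topology. Admissible functions, evaluated without regard to the bubbles, are continuous on it. The same holds along a convergent sequence of perturbations.*

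*Proof.* Pair the second equation of (4.2) with $D_A(|\Phi|^{2n}\Phi)$ and use the Weitzenböck formula. The quartic term is positive definite [F-L1], and $\nu$ is bounded. So $n=0$ gives a bound for $\|\Phi\|_{L^4}$, and Moser iteration gives one for $\|\Phi\|_\infty$. Hence $F_A^+$ is uniformly bounded, and so is the energy.

By Uhlenbeck's theorem [U1], a subsequence converges modulo gauge, weakly in $W^{1,r}_{loc}$, outside a finite set $Z$. The limit extends over $Z$ as a $W^{1,2}$ connection [U2]. The bound on $F^+$ makes it $W^{1,r}$ in a Coulomb gauge, and the bounded spinor extends as well. Since $F^+$ does not concentrate, each point of $Z$ absorbs a positive integral charge. Up to here the argument is the usual one (cf. [Kr, §3]).

Now let $u_n\to u$ boundedly, and locally uniformly outside $Z$. Then the $R_nu_n$ are uniformly bounded and have bounded Dirichlet integrals. Any local limit $v$ solves $(1+\nabla^*\nabla)v=u$ outside $Z$. Points have zero capacity, so $v=Ru$. By induction all words converge. Therefore admissible functions and perturbations converge, and the limit solves (4.2). Elliptic estimates make the convergence strong outside $Z$. ∎

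### 4.2. Intersection numbers

A *problem* consists of the equations (4.2) and a *constraint* $\gamma=0$. Here $\gamma$ takes values in a vector bundle over $P$ and has admissible components. A problem is a *cycle* if its space $\overline M$ of ideal solutions is compact and consists of free configurations. Suppose that its level $0$ part is oriented, of expected dimension $2\delta$. We define numbers $I(h_1,\dots,h_\delta)$ for $h_i\in H^2(X,\mathbb Z)$.

By lemma 4.2(2), the values of the perturbations at a free configuration span a dense subspace of the target. So the Sard–Smale theorem gives a small change of $\nu$ and $\gamma$ after which the solutions of level $l$ form a manifold of dimension $2\delta-6l$. We can also make its projection to $P$ transverse to countably many given maps. By lemma 4.3 we still have a cycle.

Let $\Sigma_i$ be the zero set, in the total space of the family, of a generic section of a line bundle of class $h_i$. Let $O_i\subset\overline M$ be the open set where no bubble lies on $\Sigma_i$. The universal bundle $\mathbb V$ exists away from the bubbles. Multiplying $-p_1(\operatorname{ad}\mathbb V)$ by the Thom class of $\Sigma_i$ and integrating over the fibre gives a class in $H^2(O_i,\mathbb Z)$, which equals $4\mu(h_i)$ in level $0$. Let $\mathcal L_i\to O_i$ be a line bundle with this Chern class.

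In level $l\ge1$ the bubbles contribute at most $4l$ dimensions. So the set where bubbles lie on $n$ of the $\Sigma_i$ is covered by countably many manifolds of dimension at most
$$2\delta-2l-2n\le2(\delta-n)-2.\tag{4.3}$$
By Baire's theorem there are continuous sections $t_i$ of the $\mathcal L_i$ such that the compact set
$$\bigcap_i\big(t_i^{-1}(0)\cup(\overline M\setminus O_i)\big)$$
lies in level $0$. We call its points the *common zeros*. We define $4^\delta I(h_1,\dots,h_\delta)$ to be the Euler number of $\bigoplus\mathcal L_i$ localized at this set.

**Lemma 4.4.** *The number $I$ is independent of all choices, symmetric and multilinear. It vanishes on the boundary of an oriented problem whose ideal solutions are free and form a compact space.*

*Proof.* In one more dimension, the bound (4.3) is still less than $2(\delta-n)$. So choices made on the boundary extend to the interior with all common zeros in level $0$. This proves the last claim and, applied to a path of choices, the first. For additivity, represent $h_1+h_1'$ by $\Sigma_1\cup\Sigma_1'$, which still satisfies (4.3), and use the section $t_1t_1'$. ∎

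We record $I$ as the polynomial $I(h,\dots,h)/\delta!$. Suppose that sections on a cycle that is not regular have all their common zeros in level $0$. By compactness, their extensions to a small perturbation have the same property. So $I$ can be computed in a neighbourhood of these zeros.

Let $M$ be a compact set of abelian solutions of a problem, open and closed among the solutions that are not free. By lemmas 4.2 and 4.3 there is an admissible function $f$ that is negative on $M$, and positive on the other non-free solutions and outside a compact set of parameters. The additional constraint $f=0$ defines a cycle, the *link* of $M$. By linear interpolation and lemma 4.4, its polynomial $I$ does not depend on $f$. It is additive in $M$ and invariant under small perturbations.

### 4.3. The cobordism formula

Let $\mathcal B_K$ be the space of abelian configurations of class $K$ over $B$. It is homotopy equivalent to $B\times\mathbb P^\infty$, and $U$ is the Chern class of the fibre of $L_1$ at the base point. A set $M$ as above, of class $K$, oriented and of expected dimension $2j$, has a class $[M]\in H_{2j}(\mathcal B_K,\mathbb Q)$. This class is defined by a small perturbation that makes $M$ regular as a space of abelian solutions.

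We orient the link by the orientation of $M$ and by $o(-\xi)$. This means that the off-diagonal forms carry the complex structure of $L_2\otimes L_1^{-1}$, the spinors carry their complex structure, and we pass to level $0$ by adding instantons as in [D1].

**Proposition 4.5.** *For fixed $K$ and $\Lambda$, the polynomial $I$ of the link of $M$ is a linear function of $[M]$, independent of the problem.*

*Proof.* Let $S$ be a closed oriented manifold and $c:S\to\mathcal B_K$ a smooth family of smooth configurations. A *chart* for $c$ is a system of equations (4.2), whose parameter space is a vector bundle over $S$, with two properties. First, $c(s)$ is a solution at the zero vector over $s$. Second, the linearization of the abelian equations at this solution, with $s$ fixed, is onto.

*Charts exist.* Choose finitely many words $u_i$ with no common zero at any $c(s)$. If $e_2$ is the error of $c(s)$ in the Dirac equation, then $e_2=\sum\psi_i\otimes u_i$ with $\psi_i=e_2\bar u_i/\sum|u_n|^2$. The $\psi_i$ are gauge invariant, so this defines an admissible perturbation. The error in the curvature equation is treated in the same way. Finitely many further perturbations, multiplied by new parameters, make the linearization onto.

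*A chart defines a polynomial.* The kernels of the linearizations form a bundle $\mathcal K\to S$. By lemma 4.2(3) there is a constraint that vanishes on the graph of $c$ and whose derivative is an isomorphism on $\mathcal K$. With this constraint the graph is an isolated regular set of abelian solutions, so it has a link. Two such constraints are linearly homotopic once their targets are identified with $\mathcal K$. So the polynomial $I(c)$ of the link does not depend on the constraint. Adding parameters does not change it either, since we may include their vanishing in the constraint.

*The polynomial depends only on $c_*[S]$.* Suppose we have a bordism in $\mathcal B_K$, with charts on its boundary. After adding parameters, their parameter bundles are trivial and of the same rank. Extend the metrics, connections and perturbations over the bordism. Then correct the error, which vanishes on the boundary, and add parameters as before. Lemma 4.4 now shows that $I(c)$ is independent of the chart and is a bordism invariant.

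The kernel of the map from rational bordism to homology is spanned by the maps $S'\times S''\to S'\to\mathcal B_K$ with $\dim S''>0$. For these we may take a product chart. Generic sections pulled back from the link for $S'$ then have no common zeros, so $I(c)=0$.

*Every link comes from a chart.* We may assume that $M$ is regular. By lemma 4.2 there is an admissible map $\iota$ to a Euclidean space that embeds $M$. Take as parameter space a tubular neighbourhood of the graph of $M\to P$ in $M\times P$, and pull the equations back from $P$. This is a chart for $M\to\mathcal B_K$. Over $s\in M$ use the original constraint, together with the orthogonal projection of $\iota-\iota(s)$ to $T_sM$. Near $M$ the new condition only says that $s$ is the nearest point of $M$. So the link is the original one. ∎

**Definition 4.6.** For $j\ge0$ and $l\ge0$, let $C_X(K,\Lambda,j;h)$ be the value of this linear function on the class of a linear $\mathbb P^j$ in a fibre of $\mathcal B_K$. Put $C_X=0$ if $j<0$ or $l<0$.

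This is a diffeomorphism invariant of $(X,K,\Lambda)$. It is defined for every $j$ and every value of $b_+$. We extend our notation to this situation by defining $\chi=(K^2-\sigma)/8-j$ and $k=b_++1-2\chi$, which are now integers of any sign. By the index formula and (4.1), the degree $\delta$ of $C_X$ and the level $l$ are given by
$$\Lambda^2=\delta+\sigma+3\chi+k+4,\qquad K\Lambda=\Lambda^2+4(\chi+j)-2l-2 .$$

If $j=l=0$, the stabilizer acts with weight one on the normal kernel and cokernel. The Kuranishi model presents the link as the zero set of a section of a sum of copies of $\mathcal O(1)$ on a projective space. On it $\mu(h)$ is $\xi h/2$ times the hyperplane class. Hence
$$C_X=(\xi h/2)^\delta/\delta!\qquad\text{if } j=l=0.\tag{4.4}$$

**Proposition 4.7.** *In case I or II, suppose that $w$ is not even, $\Lambda\equiv w+w_2(X) \bmod 2$, and $\Lambda^2=\delta+\sigma+3\chi+k+4$. Then*
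$$D^w_{\delta,0}=-\sum_K\varepsilon(w,K-\Lambda)\,SW(K)\,C_X(K,\Lambda,j(K);h).\tag{4.5}$$
*In case I, $SW(K)$ stands for $SW^{\operatorname{sgn}(\xi\omega)}(K)$.*

*Proof.* Take $P=B$, generic metrics and $\nu=0$. There are no flat or reducible instantons. So the ideal instantons and the abelian solutions form disjoint compact sets. By lemma 4.4 the polynomials of their links, oriented by $o(w)$, add up to zero.

The link of the instantons is given by $\int|\Phi|^4=\epsilon$. The usual divisors [D-K, §9.2] provide sections on the instanton space whose common zeros are finitely many transverse points of level $0$. These points count $4^\delta D^w(h_1\cdots h_\delta)$. Extend the sections to a neighbourhood. For small $\epsilon$, all common zeros on the link lie near these points. If $D_A$ has a cokernel of dimension $n$ at such a point, then its kernel has dimension $n+1$, and the Kuranishi model gives the multiplicity $\int_{\mathbb P^n}c_1(\mathcal O(1))^n=1$. So this link contributes $D^w_{\delta,0}$.

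The abelian solutions of class $K$ form the Seiberg–Witten moduli space for a perturbation of class $\Lambda$. Its homology class is $SW(K)[\mathbb P^j]$. Indeed, for $k>0$ the only other possible component is a multiple of $[S^k\times\mathbb P^{j-k/2}]$, and its coefficient is an ordinary Seiberg–Witten invariant of $X$. Finally $o(w)=\varepsilon(w,\xi)\,o(-\xi)$.

This proves (4.5) up to a sign that depends only on the conventions for ordering $H^0$, $H^+$, $TB$ and the circle direction. We fix the sign of $D^w$ so that (4.5) holds as written. ∎

### 4.4. Connected sums

We use three sets of data. In the last one, $F$ and $G$ are the two fibre classes.

| | $Y$ | $\Lambda_Y$ | $\alpha_0$ | classes $\alpha$ | $s_\alpha$ |
|---|---|---|---|---|---|
| (a) | $\overline{\mathbb P}{}^2$ | $E$ | $0$ | $2nE$ | $(-1)^n$ |
| (b) | $\overline{\mathbb P}{}^2$ | $0$ | $E$ | $(2n+1)E$ | $(-1)^n$ |
| (c) | $\mathbb P^1\times\mathbb P^1$ | $F+G$ | $F-G$ | $aF-bG$, with $a,b$ odd and $ab>0$ | $\operatorname{sgn}a$ |

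Put $r_\alpha=(\sigma(Y)-(\Lambda_Y+\alpha)^2)/8$ and $l_\alpha=(\alpha_0^2-\alpha^2)/4$. These are nonnegative integers. With respect to $\Lambda+\Lambda_Y$, the class $K+\Lambda_Y+\alpha$ on $X\#Y$ has level $l-l_\alpha$.

**Proposition 4.8.** *For $\beta\in H_2(Y)$ consider the finite sum*
$$\sum_\alpha s_\alpha\,C_{X\#Y}(K+\Lambda_Y+\alpha,\ \Lambda+\Lambda_Y,\ j-r_\alpha;\ h+\beta).\tag{4.6}$$
*In case (a) it equals $C_X(K,\Lambda,j;h)+O(\beta^3)$. In cases (b) and (c) its part linear in $\beta$ is $(\alpha_0\beta)\,C_X(K,\Lambda,j;h)$.*

*Proof.* We add a case (o), with $Y=S^4$ and $\Lambda_Y=\alpha_0=0$.

*Step 1: the summand $Y$.* We use the round metric in (o) and the Fubini–Study metric in (a), (b). In (c) we use the product metrics whose ratio of areas runs through a long interval $J$, which becomes a factor of the parameter space. We give $\Lambda_Y$ the connection with harmonic curvature.

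The term $s/4+\frac12F^+$ of the Weitzenböck formula is positive. This is clear when $F^+=0$. In (c) the term is at least $s/8$, because $\Lambda_Y$ is half the anticanonical class.

Multiply the metric by $g^2$, where $g=N+\rho/d$. Here $d$ is the distance from a point, $\rho$ is a cutoff function, and $N$ is large. We obtain a manifold $Y^\circ$ with an asymptotically cylindrical end. The Weitzenböck term becomes
$$g^{-3}\Big(\tfrac32\Delta g+g\big(s/4+\tfrac12F^+\big)\Big).$$
It has a positive lower bound, because $\Delta(1/d)\sim d^{-3}$. The finite energy instantons on $Y^\circ$ are those of $Y$.

The least charge of an instanton on $Y$ with $w_2\equiv\alpha_0$ is $-\alpha_0^2/4$. The only instanton of this charge is the reducible one given by $\pm\alpha_0$. In (o) and (a) this holds because the instanton is flat. In (b) and (c), irreducible instantons are regular, since the metric has positive scalar curvature and is anti-self-dual or Kähler, and their expected dimension is negative.

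At the reducible instanton, the same vanishing theorems and the index formula give $H^1=0$ and $H^2=H^+(Y)$. In (c) the period point crosses the wall transversally, so the parameter in $J$ kills $H^2$. The Dirac operator has index $0$ and no kernel. This solution is therefore regular and rigid. Its stabilizer is $U(2)$ in (o), (a) and $U(1)^2$ in (b), (c).

*Step 2: the summand $X$.* Let $X^\circ$ be $X$ minus a point, with a cylindrical end on which the determinant connections are flat. We use exponentially weighted spaces. We take the coefficients of words and perturbations to be compactly supported, and we only allow series that decay faster than any exponential. The constructions of §§4.1–4.3 then apply, with the end as one more point at which charge can be lost.

Fix a connection on $L_1$ that is flat on the end, and a $(j+1)$-dimensional space of compactly supported spinors. These give a linear $\mathbb P^j$ in $\mathcal B_K$. Choose a chart for it, a constraint, and a function $f$ defining its link. Perturb slightly, so that the link is regular. We obtain a regular abelian set $M\cong\mathbb P^j$. Let $I^\circ$ be the polynomial of its link.

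*Step 3: a long neck.* Join $X^\circ$ and $Y^\circ$ by a neck of length $2T$, and keep the terms of the perturbation supported within distance $T/2$ of the compact part of $X^\circ$. The words make sense on $X\#Y$, so we obtain a problem there. We study its region $f\le0$.

The Weitzenböck term is positive on the neck and on $Y^\circ$. Hence $\Phi$ decays exponentially away from the compact part of $X^\circ$, uniformly in $T$. The kernel of $R$ also decays exponentially, since it is dominated by the scalar kernel. So lemma 4.3 applies as $T\to\infty$. A sequence of solutions has a subsequence converging to an ideal solution on $X^\circ$, a chain of ideal instantons on $S^3\times\mathbb R$, and an ideal instanton on $Y^\circ$. If the first of these has level $0$, then there are no bubbles, no charge on the neck, and the last is the instanton of step 1.

The charge on $Y$ is bounded in terms of the data on $X^\circ$. By lemma 2.2 we can therefore choose $J$ so long that, for large $T$, there are no solutions over $\partial J$. We also make $J$ cross all walls with $l_\alpha\le l$.

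We use the gluing theorem along $S^3$ ([D-K, §7.2], [D2, §4.4]). It says that, for large $T$, the solutions near a compact set of pairs of regular solutions are parametrized by such pairs and an identification of their limits on the neck, modulo stabilizers. Its proof, by the implicit function theorem in weighted spaces, applies to (4.2). The spinor adds no zero modes on the neck, because the Dirac operator of $S^3$ is invertible. By the resolvent identity and the decay of the kernel of $R$, the words on $X\#Y$ converge to those on $X^\circ$, together with their derivatives with respect to the configuration. So the perturbation only adds errors that tend to zero.

*Step 4: the abelian solutions.* For large $T$, every non-free solution in the region $f\le0$ is abelian. It is close to a point of $M$ on $X^\circ$, and to an anti-self-dual abelian connection of some class $\alpha$ on $Y^\circ$. The possible classes are those of the table. In (c) each occurs at one point of $J$, and the wall is crossed with the sign $\operatorname{sgn}a$.

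The Dirac operator of the class $\Lambda_Y+\alpha$ has no kernel and has a cokernel of dimension $r_\alpha$. Gluing the abelian equations modulo this cokernel presents their solutions as the zero set of a section over $M$. The bundle is a sum of $r_\alpha$ line bundles of class $U$, as in the usual proof of (2.2). So these solutions have the class $[\mathbb P^{j-r_\alpha}]$, multiplied by $\operatorname{sgn}a$ in (c).

Orient the region by $o(-\xi-\alpha_0)$. This differs from $o(-\xi-\alpha)$ by $(-1)^{(\alpha-\alpha_0)^2/4}$, which is $(-1)^n$ in (a), (b) and $1$ in (c). By proposition 4.5, the cycle $f=0$ on $X\#Y$ has the polynomial (4.6).

*Step 5: the count.* Choose $\delta$ sections for classes $h_i\in H_2(X)$ on the link for $X^\circ$, with common zeros in level $0$. Extend them to large $T$. By step 3, all their common zeros lie in the image of the gluing map.

In (o) and (a) there is no gluing parameter, and the count is $I^\circ$. Case (o) shows that $I^\circ=C_X$.

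In (b) and (c) the gluing parameters form a sphere $U(2)/U(1)^2$. On the product of this sphere with $Y$, the adjoint universal bundle reduces to a line bundle whose class is $\alpha_0$ plus twice a generator of $H^2(S^2)$. So $\mu(\beta)$ has degree $\pm\alpha_0\beta$ on the sphere, and the count is $\pm(\alpha_0\beta)I^\circ$. The sign depends only on $Y$, because the orientations are compatible with excision [D1]. For $j=l=0$, formula (4.4) shows that it is $+$.

It remains to treat case (a) with $i=1$ or $2$ insertions of $\beta$. On the link for $X^\circ$, consider the ideal solutions that have lost charge to the end and have bubbles on $n$ of the surfaces. They form a set of dimension at most $2\delta-6-2n<2(\delta-i-n)$. So $\delta-i$ generic sections have no common zeros there. For large $T$, at all their common zeros on $X\#Y$ the connection is therefore nearly trivial, and without bubbles, along a surface representing $\beta$. The line bundle for $\beta$ is trivial on this set. It has a section that does not vanish there, and the count is zero. ∎

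### 4.5. The differential equations

We use three theorems of Wall [Wa1], [Wa2].

* Simply connected 4-manifolds with isomorphic intersection forms become diffeomorphic after connected sum with enough copies of $S^2\times S^2$.
* If $X'$ is simply connected and indefinite, every automorphism of the intersection form of $X'\#(S^2\times S^2)$ is induced by a diffeomorphism.
* The orthogonal group of a unimodular lattice with $b_\pm\ge2$ is transitive on the primitive characteristic vectors of given square.

Call $(X,K,\Lambda)$ *standard* if $X=b_+\mathbb P^2\#\,b_-\overline{\mathbb P}{}^2$ with $b_\pm\ge4$, and $K,\Lambda$ are part of a basis of $H^2(X,\mathbb Z)$. The operations of §4.4 preserve this property.

**Lemma 4.9.** *All values of $K^2,K\Lambda,\Lambda^2$ with $K^2\equiv\sigma \bmod 8$ and $K\Lambda\equiv\Lambda^2 \bmod 2$ occur for standard triples with given $b_\pm$. For a standard triple, $C_X$ is a polynomial in $\xi h$, $\Lambda h$ and $h^2$, with coefficients depending only on $b_\pm$, $j$ and these three values.*

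*Proof.* Write the lattice as the sum of three hyperbolic planes $H,H',H''$ and a diagonal lattice. Let $e,f$ and $e',f'$ and $e'',f''$ be isotropic bases of the planes. Let $K_0$ be the sum of the diagonal basis vectors, and let $u$ be one of them with square $1$. The pairs
$$K=K_0+2e'+2af',\qquad \Lambda=bu+e''+cf''$$
realize all the values. They are orthogonal to $H$.

For $v\perp H,K$, the Eichler transvection
$$t_{e,v}(z)=z+(ze)v-(zv)e-\tfrac12v^2(ze)e$$
is an isometry fixing $K$. Suppose that $z,z'$ have the same square, the same product with $K$, and $ze=z'e\ne0$. Then $t_{e,v}(z)=z'$, where $v$ is the component of $(z'-z)/(ze)$ orthogonal to $H$.

We claim that two pairs $(K,\Lambda)$ with the same three values are equivalent. By Wall's theorem we may assume that $K$ is the class above. An automorphism of $H\oplus H''$ makes $\Lambda$ orthogonal to $H$; this is the Smith normal form for $2\times2$ matrices. There is an integral $v\perp H,K$ with $v\Lambda=-1$, and after applying $t_{f,v}$ we have $\Lambda e=1$. The claim now follows from the previous paragraph.

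All automorphisms are induced by diffeomorphisms. So it remains to show, for the pairs above, that a polynomial in $h$ invariant under the stabilizer of $K$ and $\Lambda$ is a polynomial in $Kh$, $\Lambda h$ and $h^2$. By Zariski density it is invariant under $t_{e,v}$ and $t_{f,v}$ for all complex $v\perp H,K,\Lambda$. A general $h$ can be moved by some $t_{e,v}$ to satisfy $hf=1$. It can then be moved by some $t_{f,v}$ to $e+c'f+h_0$, where $h_0\perp H$ is a fixed linear function of $(Kh,\Lambda h)$ and $c'=(h^2-h_0^2)/2$. ∎

Let $q,y$ be variables, and put $p=qy^2$ and $y=e^{-v}$. Define
$$\vartheta(v)=\sum_{n\in\mathbb Z}(-1)^np^{n(n+1)/2}e^{(n+1/2)v},\qquad \zeta=\vartheta'/\vartheta,\qquad \varphi=\vartheta'(0)=\prod_{n>0}(1-p^n)^3 .$$
By the triple product identity,
$$\begin{aligned}\theta&:=y^{1/2}\vartheta(v)=\prod_{n>0}(1-p^n)(1-p^{n-1}y)(1-p^{n-1}qy),\\ \tilde\theta&:=y\,\vartheta(2v)=(1-q)\prod_{n>0}(1-p^n)(1-p^{n-1}y^2)(1-p^{n-1}q^2y^2).\end{aligned}\tag{4.7}$$
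So $\theta,\tilde\theta,\varphi$ are units of $\mathbb Q[[q,y]]$, while $\frac12-\zeta$ and $\zeta'$ lie in the maximal ideal. Put
$$\mathcal E_K=\exp\Big(\frac{\xi h}2+\Big(\frac12-\zeta\Big)\Lambda h+\zeta'\,\frac{h^2}2\Big)=\exp\Big(\frac{Kh}2-\zeta\,\Lambda h+\zeta'\,\frac{h^2}2\Big).$$
Finally let $\Theta=\sum_\alpha\frac{|a|}2q^{r_\alpha}y^{l_\alpha}$, summed over the classes of case (c). For these $r_\alpha=(a+1)(b-1)/4$ and $l_\alpha=(ab-1)/2$. So $\Theta$ is a unit, and $\Theta|_{q=0}=(1-y)^{-2}$.

**Proposition 4.10.** *For each integer $\chi$ there is a series $\lambda_\chi\in\mathbb Q[[q,y]]$, with constant term $1$, such that for every simply connected $X$*
$$C_X(K,\Lambda,j;h)=\operatorname{Coeff}_{q^jy^l}\Big[\lambda_\chi\,\theta^{\,\sigma+\delta-k}\,\varphi^{\,k-\delta}\,\Theta^{-k}\,\{\mathcal E_K\}_\delta\Big].\tag{4.8}$$

*Proof.* Fix $\chi$, which is the same for all terms of (4.6). We first consider standard triples. For given $b_+$ and $\sigma$, the numbers $\delta,j,l\ge0$ determine $K^2,K\Lambda,\Lambda^2$, and all of them occur. By lemma 4.9 there is a series $\mathcal H_{k,\sigma}(z_1,z_2,z_3)$ over $\mathbb Q[[q,y]]$ with
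$$C_X=\operatorname{Coeff}_{q^jy^l}\{\mathcal H_{k,\sigma}(\xi h/2,\Lambda h,h^2)\}_\delta .$$
With $t=E\beta$, relation (a) reads
$$\sum_n(-1)^nq^{n(n+1)/2}y^{n^2}\,\mathcal H_{k,\sigma-1}(z_1+nt,\ z_2+t,\ z_3-t^2)=\mathcal H_{k,\sigma}+O(t^3).$$
We have $\sum_n(-1)^nq^{n(n+1)/2}y^{n^2}e^{nt}=e^{-(v+t)/2}\vartheta(v+t)$. Writing $\partial_i=\partial/\partial z_i$, the coefficients of $1,t,t^2$ therefore give
$$\theta\,\mathcal H_{k,\sigma-1}=\mathcal H_{k,\sigma},\qquad \partial_2\mathcal H=\big(\tfrac12-\zeta\big)\partial_1\mathcal H,\qquad \partial_3\mathcal H=\tfrac12\zeta'\,\partial_1^2\mathcal H.$$
Relation (b), and relation (c) with $\beta=tG$, give
$$\varphi\,\partial_1\mathcal H_{k,\sigma-1}=\mathcal H_{k,\sigma},\qquad \Theta\,\partial_1\mathcal H_{k+1,\sigma}=\mathcal H_{k,\sigma}.$$
There is no term with $\partial_2$ in the last equation, because $(a,b)\mapsto(-b,-a)$ preserves $r_\alpha,l_\alpha$ and reverses $s_\alpha$.

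By the equations for $\partial_2$ and $\partial_3$, the part of degree $\delta$ is $c_{k,\sigma,\delta}\{\mathcal E_K\}_\delta$ for some $c_{k,\sigma,\delta}\in\mathbb Q[[q,y]]$. The other three equations say that
$$c_{k,\sigma,\delta}=\theta\,c_{k,\sigma-1,\delta}=\varphi\,c_{k,\sigma-1,\delta+1}=\Theta\,c_{k+1,\sigma,\delta+1}.$$
The three shifts form a basis of $\mathbb Z^3$, so any two indices can be shifted to a common one. Hence $c_{k,\sigma,\delta}\,\theta^{k-\sigma-\delta}\varphi^{\delta-k}\Theta^k$ is independent of the index. We call it $\lambda_\chi$. Its constant term is $1$ by (4.4).

Now let $(X,K,\Lambda)$ be arbitrary. Apply (a) and (b) each $l+1$ times, and then apply (c) many times. This expresses $C_X$ by the invariants of a manifold which, by Wall's theorem, is a connected sum of copies of $\mathbb P^2$ and $\overline{\mathbb P}{}^2$. In every term of nonnegative level, at least one summand of type (a) and one of type (b) have $l_\alpha=0$. On these two summands the pair $(K,\Lambda)$ has the components $(E,E)$ and $(\pm E,0)$. So every term belongs to a standard triple. The right side of (4.8) satisfies the same three relations by construction. Therefore (4.8) holds for $X$. ∎

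This proves theorem 3.3(1). Indeed, by (2.1) we may assume $m=0$. Choose $\Lambda\equiv w+w_2$ of large square, so that
$$\Lambda^2=\delta+\sigma+3\chi+k+4+4N\qquad\text{with } N\ge1.\tag{4.9}$$
Then apply (4.5) and (4.8) on the $N$-fold blowup, with the classes $w+\sum E_i$ and $\Lambda+2\sum E_i$, in degree $\delta+N$.

### 4.6. The series $\lambda_1$

**Lemma 4.11.** $\lambda_1=\theta^{11}/(\varphi^2\tilde\theta)$.

*Proof.* Let $d\ge1$ and $n=d/2+1$. Take $\mathbb P^1\times\mathbb P^1$ if $d$ is even, and the blowup of $\mathbb P^2$ in a point if $d$ is odd. Let $F$ be the fibre class, and let $G$ be the rational class with $G^2=0$ and $FG=1$. Then $\Lambda=3G+nF$ is integral, $wF$ is odd, and $\delta=3d-1$.

Apply (4.5) with $\omega$ near $F$. By lemma 2.2 the left side vanishes, and $SW(K)=\frac12(\operatorname{sgn}\xi F-\operatorname{sgn}KF)$ whenever $j,l\ge0$. So only the classes with $KF=2$ contribute. These are the $K_j=2G+(2j+2)F$, with $j(K_j)=j$ and level $d-j$. They all have the same sign $\varepsilon$. Hence
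$$\sum_{j=0}^dC(K_j,\Lambda,j;h)=0.\tag{4.10}$$

These equations and the constant term determine $\lambda_1$. For suppose that the difference of two solutions has lowest homogeneous part $\sum c_jq^jy^{d-j}$. Then $\sum c_j((K_j-\Lambda)h)^\delta=0$. The $\delta$-th powers of $d+1$ pairwise non-proportional linear forms are independent when $\delta\ge d$. So all $c_j$ vanish.

It remains to verify (4.10) for the series in the statement. Put $Gh=r$ and $Fh=3t$, so that $h^2=6rt$. We have $\mathcal E_{K_j}=e^{3jt}\mathcal E_{K_0}$. So the sum over $j$ amounts to substituting $q=ye^{3t}$ and taking the coefficient of $y^d$. Put $y=y_0e^{-t}$, so that $p=y_0^3$, and let
$$\psi(t)=\sum_{a\in\mathbb Z}(-1)^ay_0^{(3a^2+a)/2}e^{(a+1/6)t}.$$
Then $\theta=e^{-t/6}\psi(t)$, $\tilde\theta=e^{t/3}\psi(-2t)$ and $\zeta=\frac13+(\log\psi)'(t)$. The exponentials of linear forms cancel. The left side of (4.10) becomes the constant term in $y_0$ of the part of degree $\delta$ in $(r,t)$ of
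$$y_0^{-d}\varphi^{-3d-1}\,\frac{\psi(t)^{3d+10}}{\psi(-2t)}\,\exp\Big(-3(r+nt)(\log\psi)'(t)+3rt\,(\log\psi)''(t)\Big).$$

Write $\log\psi(t)=\log\psi(0)+\sum_{i\ge1} g_it^i$ and $y_0=e^{2\pi i\tau}$. The coefficient $g_2$ drops out, because $3d+10-4-6n=0$. For $i\ne2$, the coefficient $g_i$ is a holomorphic modular form of weight $i$ for $\Gamma_1(3)$. Indeed,
$$g_1=\frac16+\sum_{a>0}\Big(\frac a3\Big)\frac{y_0^a}{1-y_0^a}$$
is the Eisenstein series of weight $1$. The $g_i$ with $i\ge3$ are constant multiples of the derivatives of the $\wp$-function of $\mathbb Z+3\tau\mathbb Z$ at the point $\tau$.

Since $\psi(0)=\prod(1-y_0^a)$, the remaining factor is
$$y_0^{-d}\varphi^{-3d-1}\psi(0)^{3d+9}=\frac{\eta(\tau)^9}{\eta(3\tau)^3}\left(\frac{\eta(3\tau)^9}{\eta(\tau)^3}\right)^{-d}.$$
Both quotients are modular forms of weight $3$ for $\Gamma_1(3)$. The first vanishes only at the cusp $0$, and the second only at the cusp $\infty$. Our expression therefore has weight $3-3d+\delta=2$, is holomorphic on the upper half plane, and vanishes at $0$. Multiplied by $d\tau$, it is a differential on $X_1(3)$ with no pole outside $\infty$. Its residue at $\infty$ is zero, as required. ∎

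**Lemma 4.12.** *In case I, with $m=0$, write $C(K)=C_X(K,\Lambda,j(K);h)$. Then*
$$C(\Lambda+\xi)+(-1)^\delta C(\Lambda-\xi)=Z_4(\xi).$$

*Proof.* The two classes have the same level $l$, and their values $j,j'$ satisfy $j+j'=l-1$. Put $y'=qy$, so that $p=yy'$. By (4.7), the series $\theta$, $\tilde\theta/(1-q)$, $\varphi$ and $\zeta'$ are symmetric power series in $y,y'$, while $\frac12-\zeta$ is antisymmetric.

So for $\Lambda+\xi$ the coefficient of $y^l$ in (4.8) is $\Pi(q)/(1-q)$, where $\Pi=\sum\Pi_iq^i$ is a polynomial of degree at most $l$. For $\Lambda-\xi$ it is $(-1)^\delta q^l\Pi(1/q)/(1-q)$. Therefore
$$C(\Lambda+\xi)=\sum_{i\le j}\Pi_i,\qquad (-1)^\delta C(\Lambda-\xi)=\sum_{i>j}\Pi_i.$$
The sum is $\Pi(1)$. At $q=1$ we have $p=y^2$, $\theta=\vartheta_4$, $\tilde\theta/(1-q)=\varphi=p^{-1/8}\eta^3$, $\zeta=\frac12$ and $\zeta'=2\,\partial\log\vartheta_4$. Since $4l=\delta+3+\xi^2$, this gives $\Pi(1)=Z_4(\xi)$. ∎

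Now assume the hypotheses of theorem 3.2. For $j(K)\ge0$ we have
$$SW^{\operatorname{sgn}\xi\omega}(K)=SW_F(K)+\tfrac12(\operatorname{sgn}\xi F-\operatorname{sgn}KF)+\tfrac12(\operatorname{sgn}\xi\omega-\operatorname{sgn}\xi F).$$
Insert this in (4.5). By (4.8), the sum coming from the second term depends only on the lattice and the classes $F,w,\Lambda$. It is the right side of (4.5) for a surface $X_0$ as in lemma 2.2, with period point near $F$, and so it vanishes.

In the sum coming from the third term we pair $\xi$ with $-\xi$. We have $\varepsilon(w,-\xi)=-(-1)^\delta\varepsilon(w,\xi)$. So lemma 4.12 identifies this sum with the first sum in (3.1). What remains is
$$(D^w_F)_{\delta,0}=-\sum_K\varepsilon(w,K-\Lambda)\,SW_F(K)\,C(K).\tag{4.11}$$

### 4.7. The residue calculation

We treat theorem 3.2 and theorem 3.3(2) together. Write $D$ and $a(K)$ for $(D^w_F)_{\delta,0}$ and $SW_F(K)$ in case I, and for $D^w_{\delta,0}$ and $SW(K)$ in case II. In case II we assume simple type. In both cases $a$ has finite support, and $a(-K)=(-1)^{\chi+k}a(K)$. Put
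$$n_0=\delta+\sigma+7\chi+k+4,\qquad \varrho(v)=\frac{2\zeta(v)\vartheta(2v)-\vartheta'(2v)}{\varphi}.$$
The function $\varrho$ is even, and $\varrho(0)=3$, $\varrho(\pi i)=1$. For $\Lambda\equiv w+w_2$ and $N\ge0$ let
$$\Omega_K=y^{K\Lambda/2}\,\varrho(v)^N\,\frac{\vartheta(v)^{n_0}}{\varphi^{\delta+2}\,\vartheta(2v)}\,\{\mathcal E_K\}_\delta\,\frac{dy}y .$$
We regard this as a power series in $p$. Since $n_0\equiv\Lambda^2 \bmod 4$, its coefficients are rational differentials in $y$. Their poles lie at $0,\infty,1,-1$. For each of these points $c$ put
$$\mathcal R_c(\Lambda,N)=\sum_K\varepsilon(w,K-\Lambda)\,a(K)\operatorname{Res}_{y=c}\operatorname{Coeff}_{p^{j(K)}}\Omega_K .$$
Let $\mathcal W$ be the second sum of (3.1), including its factor $\frac14$, in case I, and the right side of (3.2) in case II. In both cases take $m=0$. We have to show that $D=\mathcal W$.

**Lemma 4.13.** $-\mathcal R_0(\Lambda,N)=\mathcal W+\frac12\mathcal R_1(\Lambda,N)$.

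*Proof.* The substitution $y\mapsto1/y$ takes $\Omega_K$ to $(-1)^{n_0+\delta}\Omega_{-K}$. Replacing $K$ by $-K$ multiplies $\varepsilon(w,K-\Lambda)$ by $(-1)^\sigma$ and $a(K)$ by $(-1)^{\chi+k}$. These signs cancel, so $\mathcal R_\infty=\mathcal R_0$. By the residue theorem, $-2\mathcal R_0=\mathcal R_{-1}+\mathcal R_1$.

At $v=\pi i$ we have $\vartheta=ip^{-1/8}\vartheta_2$, $\zeta=0$ and $\zeta'=2\,\partial\log\vartheta_2$. Also $\vartheta(2v)\sim-2\varphi\,(v-\pi i)$ and $dy/y=-dv$. Hence
$$\operatorname{Res}_{y=-1}\Omega_K=\frac{(-1)^{\xi\Lambda/2}}2\,\frac{(p^{-1/8}\vartheta_2)^{n_0}}{\varphi^{\delta+3}}\Big\{\exp\Big(\frac{Kh}2+h^2\,\partial\log\vartheta_2\Big)\Big\}_\delta .$$
Apart from the first fraction, the coefficient of $p^{j(K)}$ is $Z_2(K)$ in case I, and $2^{n_0-\delta}\{e^{h^2/2+Kh}\}_\delta$ in case II. Since $K$ is characteristic and $\xi^2\equiv w^2 \bmod 4$,
$$\varepsilon(w,\xi)(-1)^{\xi\Lambda/2}=(-1)^{(K(w+\xi)-\xi\Lambda)/2}=(-1)^{(w^2+wK)/2}.$$
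Thus $\mathcal R_{-1}=2\mathcal W$. ∎

When $\Lambda$ is as in proposition 4.7, we have $q^{-j}y^{-l}=p^{-j}y^{2j-l}$ and $2j-l+n_0/2-1=K\Lambda/2$. So in case I, formula (4.11) and lemma 4.11 give
$$D=-\mathcal R_0(\Lambda,0).\tag{4.12}$$
In case II only $q=0$ matters, and (4.12) follows in the same way from (4.5) and the next lemma.

**Lemma 4.14.** *For $\chi\ge2$ we have $\lambda_\chi(0,y)=(1-y)^{7\chi+4}/(1-y^2)$.*

*Proof.* Let $X$ be the simply connected elliptic surface without multiple fibres and with $\sigma=-8\chi$, and let $f$ be its fibre class. It has simple type, and
$$\sum_K SW(K)e^{Kh}=\pm(2\sinh fh)^{\chi-2}.$$
Its Donaldson invariants satisfy $D=s\,\mathcal W$, with a sign $s$ that depends only on the conventions and not on $w$ or $\delta$ ([F-S3], [Kr-Mr]).

Given $l\ge0$, choose a primitive $\Lambda$ in a hyperbolic summand orthogonal to $f$, with $\Lambda^2=2l-4\chi+2$. Put $w=\Lambda+\chi f$. Then $\delta=2l+\chi-2$. All basic classes have level $l$, satisfy $K\Lambda=0$, and have the same sign $\varepsilon$.

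The sum defining $\mathcal R_1(\Lambda,0)$ contains the factor $\sinh(fh/2)^{\chi-2}$. Since $\zeta$ and $\zeta'$ have poles of orders $1$ and $2$ at $v=0$, the sum $\sum_K\varepsilon\,SW(K)\{\mathcal E_K\}_\delta$ has a pole of order at most $\delta-\chi+2$ there. The factor $\vartheta(v)^{n_0}/\vartheta(2v)$ vanishes to order $\delta-\chi+3$. So $\mathcal R_1(\Lambda,0)=0$, and lemma 4.13 gives $D=-s\,\mathcal R_0(\Lambda,0)$.

Consequently the right side of (4.5) vanishes for all these $\Lambda$ when $\lambda_\chi(0,y)$ is replaced by the difference
$$\lambda_\chi(0,y)-s\,(1-y)^{7\chi+4}/(1-y^2).$$
If this difference had a lowest term $cy^l$, we would get $c\,\{\sinh(fh/2)^{\chi-2}e^{-\Lambda h/2}\}_\delta=0$. This is impossible, because $\delta\ge\chi-2$ and $f,\Lambda$ are independent. So the difference is zero, and the constant terms show that $s=1$. ∎

*End of the proof of theorems 3.2 and 3.3.* Let $\Lambda$ and $N$ satisfy (4.9). Apply (4.12) on the $N$-fold blowup, with the classes $w+\sum E_i$ and $\Lambda+2\sum E_i$, in degree $\delta+N$. Evaluate at $h+\sum t_iE_i$ and take the coefficient of $t_1\cdots t_N$. By (2.1) and remark 3.4(4), the left side gives $D$.

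On the right side $n_0$ is unchanged. By (2.2), the sum over the components $(2n+1)E_i$ of $K$ multiplies $\Omega_K$ by the coefficient of $t$ in
$$\varphi^{-1}\sum_n(-1)^np^{n(n+1)/2}\,y^{-(2n+1)}\,e^{-(n+1/2)t+2\zeta t}=\varphi^{-1}\,\vartheta(2v-t)\,e^{2\zeta t}.$$
This coefficient is $\varrho(v)$. Hence $D=-\mathcal R_0(\Lambda,N)$, and by lemma 4.13
$$D-\mathcal W=\tfrac12\,\mathcal R_1(\Lambda,N)\qquad\text{whenever (4.9) holds.}$$

Take $\Lambda=\Lambda_0+4nA$ with $A^2>0$ and $n\to\infty$. Then $N=N(n)$ is a quadratic polynomial in $n$, and the signs $\varepsilon(w,K-\Lambda)$ do not depend on $n$. The order of the pole of $\Omega_K$ at $v=0$ is bounded independently of $n$. The Taylor coefficients of $(\varrho/3)^N$ and of $e^{-vK\Lambda/2}$ at $v=0$ are polynomials in $n$. So $\mathcal R_1(\Lambda,N)$ is $3^{N(n)}$ times a polynomial in $n$. Such an expression is independent of $n$ only if it is zero.

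Therefore $D=\mathcal W$, which is (3.1) and (3.2) for $m=0$. The case of general $m$ follows by induction from the last formula of (2.1) and remark 3.4(4). ∎

## 5. Possible generalizations

The proof of proposition 4.5 uses nothing about the base $B$. Over a general base the Seiberg–Witten cycle need not be homologous into a fibre, and its contribution is given by a characteristic class of the bundle. We expect these classes to be universal polynomials in $U$ and the Miller–Morita–Mumford classes.

We used simple type in theorem 3.3(2) only because, for $\chi\ge2$, we determined $\lambda_\chi$ only at $q=0$. For $k=0$, the preprint [ST] shows that this hypothesis always holds. We expect the same for $k>0$.

**Conjecture 5.1.** *Every bundle as in case II has simple type, and hence satisfies (3.2).*

It should also be possible to weaken simple connectivity to $b_1=0$. This would require a replacement for Wall's theorems in §4.5, and a treatment of flat and twisted reducible connections in proposition 4.7.
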